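\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\lm}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{center}
{\large\bf The Critical Contact Process on Galton--Watson Trees:\\
Mean-Field Exponents and Their Breakdown}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the contact process on a Galton--Watson tree near its survival threshold. Under an explicit condition on the offspring law, satisfied by every Poisson law of mean at least $25$, we prove that the mean outbreak size, the survival probability and the tail of the critical outbreak size have the mean-field exponents. We also show that this behavior is not universal. Every supercritical offspring law with an exponential tail has arbitrarily small perturbations, again with exponential tails, for which the mean outbreak size is finite at the critical point. Both results use branching processes embedded in the infection, following an idea of Comets and Yoshida, together with a new bound on the Green function of the contact process on an arbitrary tree. This bound also gives a weak survival phase on Poisson trees of mean at least $19$.
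\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We consider an infection spreading on a Galton--Watson tree $T$ with offspring law $\nu$, whose mean $m$ is assumed throughout to lie in $(1,\infty)$. At time $0$ only the root $o$ is infected. An infected vertex recovers at rate $1$ and infects each neighbor at rate $\lm$. This is the contact process on $T$, and the tree plays the role of a random environment. The Poisson case is of special interest, being the local limit of the SIS epidemic on the sparse Erd\H{o}s--R\'enyi graph.

Let $R$ be the set of vertices which are ever infected. Averaging over both the tree and the process, we set
\[
\theta(\lm)=P_\lm(|R|=\infty),\qquad \chi(\lm)=E_\lm|R|,\qquad
\lm_1=\inf\{\lm:\theta(\lm)>0\}.
\]
The first question of this paper is:
\begin{equation}\label{Q1}
\text{How do $\chi$, $\theta$ and the law of $|R|$ behave at and near $\lm_1$?}
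\end{equation}
Mean-field theory (see \cite{PCVV} for a review) treats the infection as a branching process. When $\lm_1>0$, it suggests that
\begin{equation}\label{MF}
\chi(\lm_1-\e)\asymp\e^{-1},\qquad \theta(\lm_1+\e)\asymp\e,\qquad
P_{\lm_1}(|R|\ge k)\asymp k^{-1/2},
\end{equation}
as $\e\downarrow0$ and $k\to\infty$. However, $T$ may contain rare regions, such as vertices of large degree, which keep the infection alive for a long time. The effect of rare regions on networks is discussed in the physics literature, e.g.\ in \cite{MJCO}. This leads to a second question:
\begin{equation}\label{Q2}
\text{Does (\ref{MF}) hold for every offspring law with $\lm_1>0$?}
\end{equation}
We prove (\ref{MF}) for an explicit class of laws, which includes the Poisson laws of mean at least $25$, and we answer (\ref{Q2}) in the negative.

Our starting point is the work of Comets and Yoshida \cite{CY} on branching random walks in space-time random environment. They use superadditivity to find a finite block on which the mean population in a fixed environment is large. Restarting block after block, they embed a supercritical branching process. We use this idea in the contrapositive. For $\lm\le\lm_1$ no such embedding can succeed, so each attempted embedding gives an upper bound. We use three embeddings, and the last one, like that of \cite{CY}, exploits many independent trials which share one environment.

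\medskip\noindent{\bf Notations.}
For $v\in T$, we write $|v|$ for its generation, $k_v$ for its number of children, and $T_v$ for the subtree formed by $v$ and its descendants. The generating function of $\nu$ is $f$. The law of the process given the tree is $P^T$, and $\|\cdot\|_p$ is the $L^p$ norm with respect to the law of the tree. We often drop the index $\lm$. Constants $C,c_1,c_2,\ldots\in(0,\infty)$ may depend on $\nu$, and $C$ may change from line to line. We write $g\asymp h$ if $g/h$ stays between two such constants.

\subsection{Backgrounds}

Let $\lm_2\ge\lm_1$ be the infimum of the rates for which the root is reinfected infinitely often with positive probability. The interval $(\lm_1,\lm_2)$ is the weak survival phase. On regular trees, (\ref{Q1}) has been answered.

\begin{theorem}
Consider the regular tree of degree at least $3$.
\begin{description}
\item[a)] \cite{Pe,Li96,St,MSZ} One has $\lm_1<\lm_2$ and $\theta(\lm_1)=0$.
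\item[b)] \cite{Wu,Sch,BW} The triangle condition holds, and so does (\ref{MF}), with the size of the outbreak measured by the total infected time.
\end{description}
\end{theorem}

For random trees, the known results concern mainly the location of the threshold.

\begin{theorem}
Consider the Galton--Watson tree with offspring law $\nu$.
\begin{description}
\item[a)] \cite{HD,BNNS} One has $\lm_1>0$ if and only if $\nu$ has an exponential tail, that is, $f(x)<\infty$ for some $x>1$.
\item[b)] \cite{NNS} One has $\lm_1\le1/(m-1)$. For Poisson laws, $m\lm_1\to1$ as $m\to\infty$.
\end{description}
\end{theorem}

By \cite{NNS,JLM}, $\lm_1$ is also the threshold for exponentially long survival on the corresponding configuration model. The closest earlier work on (\ref{Q1}) is that of Huang \cite{Hu}, who proved extinction at $\lm_1$ and continuity of $\theta$, also by embedding a branching process. For power laws, where $\lm_1=0$, the behavior of $\theta$ near $0$ was found in \cite{MVY}. To our knowledge, no critical exponent has been determined on a non-deterministic Galton--Watson tree with $\lm_1>0$.

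A weak survival phase is known for certain laws of bounded support \cite{PS}, and in some cases for a variant with degree-normalized rates \cite{Su}. We know of no earlier result of this kind for the Poisson tree. The usual comparison with branching random walk does not help there: when the degrees are unbounded, that walk survives locally at every positive rate.

\subsection{The associated free energy}

Let $b_n(\lm)$ be the expected number of vertices of $R$ in generation $n$, so that $\chi=\sum_{n\ge0}b_n$.

\begin{proposition}\label{free}
For $\lm>0$, the limit
\[
\Psi(\lm)=\lim_{n\to\infty}\frac1n\ln b_n(\lm)=\sup_{n\ge1}\frac1n\ln b_n(\lm)
\]
exists, and $\Psi(\lm)>0$ implies $\lm>\lm_1$. In other words,
\begin{equation}\label{b1}
b_n(\lm)\le1\quad\text{for all $n\ge0$ and $\lm\le\lm_1$.}
\end{equation}
\end{proposition}

This is the counterpart of the survival criterion of \cite{CY}. Similar statements, with time in place of the generation, appear in \cite{MSZ,Hu,NNS}. We give the short proof in section \ref{sec:embed}. Since $b_1\ge m\lm/(1+\lm)$, it contains the bound $\lm_1\le1/(m-1)$.

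\section{The results}

\subsection{Mean-field exponents and their breakdown}

We introduce the following condition: there exists $\bar\lm>\lm_1$ such that
\begin{equation}\label{M}
f(\bar x)\le64\quad\text{and}\quad \bar u\,m\,f'(\bar x)^{1/6}<1,
\qquad\text{where }\ \bar u=6\bar\lm^2,\quad \bar x=(1+2\bar u)^6 .
\end{equation}
For $m>2$ one may try $\bar\lm=1/(m-2)$, and the condition then involves $\nu$ only.

\begin{theorem}[mean-field behavior]\label{thmMF}
Suppose (\ref{M}). This holds in particular if $\nu$ is Poisson with mean at least $25$. Then:
\begin{description}
\item[a)] $\chi(\lm)\asymp(\lm_1-\lm)^{-1}$ for $0\le\lm<\lm_1$.
\item[b)] $\theta(\lm)\asymp\lm-\lm_1$ as $\lm\downarrow\lm_1$.
\item[c)] $P_{\lm_1}(|R|\ge k)\asymp k^{-1/2}$ for $k\ge1$.
\end{description}
\end{theorem}

\noindent{\bf Remarks:} {\bf 1)} For the Poisson law of mean $d$ and $\bar\lm=1/(d-2)$, condition (\ref{M}) reads
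\[
d(\bar x-1)\le\ln64,\qquad \frac{6\,d^{7/6}}{(d-2)^2}\,e^{d(\bar x-1)/6}<1 .
\]
Both left-hand sides decrease in $d$. At $d=25$ they are less than $3.61$ and $0.89$, respectively, while $\ln 64>4$.

\smallskip\noindent{\bf 2)} Fix $A>0$. If $\sum_k\nu(k)e^{k/(Am)}\le2$ and $m$ is large enough in terms of $A$, the same choice $\bar\lm=1/(m-2)$ gives $f(\bar x)\le2$ and $f'(\bar x)\le4Am$. Thus (\ref{M}) holds. This covers geometric and binomial laws of large mean.

\medskip
We now turn to question (\ref{Q2}). Below, $c_0\in(0,1)$ is the absolute constant in the survival estimate (\ref{star}) for star graphs.

\begin{theorem}[breakdown of mean-field behavior]\label{thmB}
\ \begin{description}
\item[a)] Suppose that
\begin{equation}\label{B}
\liminf_{k\to\infty}\frac1k\ln\nu([k,\infty))>-c_0\min(\lm_1,1/2)^2 .
\end{equation}
Then $\chi(\lm_1)<\infty$. In particular, $\chi$ is bounded on $[0,\lm_1]$ and $P_{\lm_1}(|R|\ge k)=o(1/k)$.
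\item[b)] Let $\nu_0$ be any law with an exponential tail and mean larger than $1$. For every small enough $a>0$ there is $\e_0>0$ such that, for $0<\e\le\e_0$, the law
\begin{equation}\label{pert}
\nu(k)=(1-\e)\nu_0(k)+\e(1-e^{-a})e^{-ak},\qquad k\ge0,
\end{equation}
has $\lm_1>0$ and satisfies (\ref{B}).
\end{description}
\end{theorem}

\noindent{\bf Remarks:} {\bf 1)} As $\e\to0$, the law (\ref{pert}) converges to $\nu_0$ in total variation, and each of its moments converges as well. So the first and third relations in (\ref{MF}) can be destroyed by an arbitrarily small perturbation, even for the laws of Theorem \ref{thmMF}.

\smallskip\noindent{\bf 2)} Both theorems compare the tail of $\nu$ with $e^{-\lm_1^2k}$, up to a constant in the exponent. The reason is that a vertex with $k$ children keeps the infection for a time exponential in $\lm^2k$.

\subsection{More on the phase diagram}

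The upper bound in Theorem \ref{thmMF}(a) needs no assumption.

\begin{proposition}\label{sharp}
For every $\nu$ and every $\lm<\lm_1$, one has $\chi(\lm)\le C/(\lm_1-\lm)$.
\end{proposition}

Our estimates also separate the two critical values.

\begin{proposition}\label{weak}
If $f(1+6\lm^2y)\le y$ for some $y\ge1$, then $\lm\le\lm_2$. For the Poisson law of mean $d$, it follows that $\lm_2\ge(6ed)^{-1/2}$, and hence that $\lm_1<\lm_2$ when $d\ge19$.
\end{proposition}

The order $d^{-1/2}$ is the same as on regular trees \cite{Pe}.

The two theorems do not cover all offspring laws. In particular, we do not determine the critical behavior for Poisson laws of mean less than $25$. Nor do we determine the behavior of $\theta$ under (\ref{B}). There, Theorem \ref{thmB} suggests an analogy with the branching random walk killed at a barrier. That process has finite mean progeny at criticality \cite{AB}, and its survival probability vanishes faster than any power \cite{GHS}.

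\begin{conjecture}
Under (\ref{B}), $\theta(\lm_1+\e)=o(\e^p)$ as $\e\downarrow0$, for every $p$.
\end{conjecture}

\section{Preliminaries}

\subsection{Construction of the process}

We use the graphical construction \cite{Li99}. Each vertex carries a Poisson process of recovery marks of rate $1$, and each directed edge carries a Poisson process of arrows of rate $\lm$. An infection path runs forward in time, avoids recovery marks, and may jump along arrows. The \emph{marks of a subtree} are the recovery marks of its vertices and the arrows between its vertices. The process on a subtree uses these marks only.

A path from the root cannot use the marks of $T_v$ before it reaches $v$. Hence, given that $v\in T$, the event $\{v\in R\}$ and the first infection time of $v$ are independent of $T_v$ and its marks. The paths in $T_v$ which start from $v$ at that time form an independent copy of the whole model, contained in the original process. We call this a \emph{restart} at $v$.

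To reach $v$ by time $t$, one needs arrows in increasing time order along the geodesic from $o$ to $v$. Therefore
\begin{equation}\label{speed}
P^T(v\text{ is reached by time }t)\le(\lm t)^{|v|}/|v|!\,.
\end{equation}
In particular, $\{|R|=\infty\}$ coincides a.s.\ with the event that the infection never dies out.

Let $L_v$ be the total time during which $v$ is infected, and set
\[
W=\sum_{v\in T}(1+k_v)L_v .
\]
For a child $c$ of a vertex $p$, let $L^c$ be the total time during which $p$ is infected in the process on $T\setminus T_c$. Let $\mathcal F_c$ be generated by $T$ and the marks of $T\setminus T_c$. Then $\{L^c>0\}=\{p\in R\}$ a.s., and
\begin{equation}\label{enter}
P(c\in R\mid\mathcal F_c)=1-e^{-\lm L^c}.
\end{equation}
We fix once and for all $\eta\in(0,1)$ with $m(1-\eta)>1$. The first infection of $p$ lasts for an exponential time, so
\begin{equation}\label{short}
P(L^c\le\eta\mid T\text{ and all marks except those of }T_p)\le\eta\quad\text{on }\{p\in R\}.
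\end{equation}

We will use the following estimate from \cite[Lemma 3.1]{MVY}, which goes back to \cite{BBCS}. There is an absolute constant $c_0\in(0,1)$ such that, for each $\lm\in(0,1)$ and all large $k$, the process on the star with $k$ leaves, started from the center, satisfies
\begin{equation}\label{star}
P_\lm\big(\text{the infection is alive at time }\exp(c_0\lm^2k)\big)\ge1/4 .
\end{equation}

\subsection{Complements on the Green function}

In a fixed tree, let $p_t(x,y)$ be the probability that there is an infection path from $(x,0)$ to $(y,t)$. By self-duality and additivity,
\[
p_t(x,y)=p_t(y,x),\qquad p_{s+t}(x,y)\le\sum_zp_s(x,z)p_t(z,y).
\]
We set $G^t(x,y)=\int_0^tp_s(x,y)\,ds$ and $G=G^\infty$, so that $G(o,y)=E^TL_y$. We write $G^t_c$ and $G_c$ for the same quantities computed in $T_c$. If $c$ is a child of $p$, a decomposition at the last jump from $p$ to $c$ gives
\begin{equation}\label{last}
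G^t(o,y)\le\lm\,G^t(o,p)\,G^t_c(c,y),\qquad y\in T_c .
\end{equation}

Put $u=6\lm^2$. On a finite rooted tree, we define recursively from the leaves
\[
Y_v=\prod_{c\text{ child of }v}(1+uY_c).
\]
On an infinite tree, $Y_v\in[1,\infty]$ is the increasing limit obtained by cutting the tree at a generation which tends to infinity. Let $\partial(v)$ be the set of children of strict ancestors of $v$ which do not lie on the geodesic from $o$ to $v$.

\begin{proposition}\label{green}
On every locally finite rooted tree, the following hold.
\begin{description}
\item[a)] $\displaystyle\sum_yG(o,y)^2\le Y_o$, \ and \ $\displaystyle G(o,v)^2\le u^{|v|}\,Y_v\prod_{c\in\partial(v)}(1+uY_c)$ for all $v$.
\item[b)] For weights $w_y\ge0$ and $g(z)=\sum_yG(z,y)w_y$,
\[
E^T\Big[\Big(\sum_yw_yL_y\Big)^2\Big]\le g(o)^2+2\sum_zG(o,z)g(z)^2 .
\]
\end{description}
\end{proposition}

The proof is in the Appendix. Part (a) builds on a recursion of Bhamidi, Nam, Nguyen and Sly \cite[Lemma 3.3]{BNNS}, in which each child carries a factor $\lm$. The new point is that each child carries $\lm^2$. This keeps the bound finite beyond $\lm_1$ when (\ref{M}) holds.

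On the Galton--Watson tree, the factors in (a) depend on disjoint subtrees. Hence, if $s>0$ and $E(1+uY_o)^s\le x$, then
\begin{equation}\label{moment}
E\sum_{|v|=n}G(o,v)^{2s}\le f(x)\,\big(u^sf'(x)\big)^n .
\end{equation}

\section{Proofs}

\subsection{Proof of Propositions \ref{free} and \ref{sharp}}\label{sec:embed}

\begin{proof}[Proof of Proposition \ref{free}]
Let $b_{n,k}$ be the expected number of vertices $v$ of generation $n$ which are reached by a path that stays in generations less than $n+k$ before it arrives at $v$. Then $b_{n,k}\uparrow b_n$ as $k\to\infty$. Restarting in generation $n$ gives
\[
b_{n+n',k}\ge b_{n,k}\,b_{n',k},\qquad b_{n+k,0}\ge b_{n,k}\Big(\frac{m\lm}{1+\lm}\Big)^k .
\]
The first inequality shows that $\ln b_n$ is superadditive, so $\Psi$ exists.

Suppose that $\Psi(\lm)>0$, and choose $n,k$ with $b_{n,k}(\lm)>1$. Hitting probabilities on a finite tree are continuous in $\lm$. By Fatou's lemma, $b_{n,k}(\lm')>1$ for some $\lm'<\lm$. The two inequalities above give $b_{N,0}(\lm')>1$ for $N=jn+k$ with $j$ large.

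Restart the process at each vertex counted by $b_{N,0}$, and iterate. The restarts use disjoint parts of the tree and disjoint sets of marks. They therefore form a Galton--Watson process of mean $b_{N,0}(\lm')>1$. Thus $\theta(\lm')>0$ and $\lm>\lm_1$.
\end{proof}

The second embedding uses additional arrows. Let $\lm<\lm_1$ and $\delta\in(0,1]$. Run the process at rate $\lm$, and add independent \emph{new} arrows at rate $\delta$. Let $N$ be the number of vertices $c\notin R$ which receive a new arrow from their parent while the parent is infected in the process of rate $\lm$.

\begin{lemma}\label{sprinkle}
The Galton--Watson process with offspring variable $N$ survives with probability at most $\theta(\lm+\delta)$. Moreover,
\[
EN\ge c_1\delta\,\chi(\lm),\qquad E[N(N-1)]\le\delta^2E_\lm W^2 .
\]
\end{lemma}

\begin{proof}
The set $R$ is a.s.\ finite. The subtrees of the vertices counted by $N$ are disjoint, and neither they nor their marks have been examined. Restarting at these vertices gives the first claim. Given the process of rate $\lm$, the variable $N$ is dominated by a Poisson variable of mean $\delta W$. This gives the last claim.

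If $c\notin R$, its parent is infected for a total time $L^c$. So $c$ is counted with conditional probability $e^{-\lm L^c}(1-e^{-\delta L^c})$ given $\mathcal F_c$. The expected number of vertices $c$ in generation $n+1$ with $L^c>0$ is $mb_n$. By (\ref{enter}) and (\ref{short}),
\[
E\sum_{|c|=n+1}e^{-\lm L^c}\,{\bf1}\{L^c>\eta\}\ge m(1-\eta)b_n-b_{n+1}.
\]
We sum over $n\le n_0$ and use $b_{n_0+1}\le1=b_0$, which is (\ref{b1}). Letting $n_0\to\infty$, we get
\[
EN\ge(1-e^{-\delta\eta})\big(m(1-\eta)-1\big)\chi(\lm).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Take $\delta=\min(1,(\lm_1-\lm)/2)$. Then $\theta(\lm+\delta)=0$, so $EN\le1$ in Lemma \ref{sprinkle}.
\end{proof}

\subsection{A reverse H\"older inequality}

In this subsection and the next we suppose (\ref{M}). The purpose of this subsection is to show that the mean infected time in a fixed tree has higher moments comparable to its average, uniformly across $\lm_1$. For $t\in[1,\infty]$, we set
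\[
h^t_v=\sum_{y\in T_v}G^t_v(v,y)(1+k_y),\qquad X^t(\lm)=Eh^t_o,\qquad X(\lm)=X^\infty(\lm)=E_\lm W .
\]
Note that $h^t_o\ge1-e^{-1}>1/2$.

Let $\wh T$ be obtained by joining $o$ to the root $o'$ of an independent copy of $T$. In $\wh T$, every vertex $z$ has degree $\deg z=1+k_z$. The law of $(\wh T,o)$, biased by $1/\deg o$, is unimodular \cite[Example 1.1]{AL}. Equivalently,
\begin{equation}\label{mtp}
E\sum_z\deg z\;F(o,z)=E\sum_z\deg z\;F(z,o)
\end{equation}
for every isomorphism-invariant function $F\ge0$ of the tree and two vertices. Let $\wh G^t$ be the Green function of $\wh T$, which dominates $G^t$, and let
\[
\wh h^t(z)=\sum_y\wh G^t(z,y)\deg y,\qquad \wh B(z)=\sum_y\wh G(z,y)^2 .
\]
By (\ref{mtp}) and the symmetry of $\wh G^t$, every invariant function $\phi\ge0$ satisfies
\begin{equation}\label{mtp2}
E\sum_z\deg z\;\wh G^t(o,z)\phi(z)=E\big[\phi(o)\,\wh h^t(o)\big].
\end{equation}

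\begin{lemma}\label{RH}
Uniformly in $\lm\le\bar\lm$ and $t\in[1,\infty]$,
\[
\|\wh B(o)\|_6\le C,\qquad \|\wh h^t(o)\|_3\le C\,X^t(\lm).
\]
Moreover, $X^t(\lm)<\infty$ when $t<\infty$.
\end{lemma}

\begin{proof}
We compute $Y$ with $u=\bar u$, which is allowed because $G$ increases with $\lm$. If $\|Y_c\|_6\le2$ for the children $c$ of $v$, then $E(1+\bar uY_c)^6\le\bar x$, and so $EY_v^6\le f(\bar x)\le2^6$. By induction on the generation at which the tree is cut, $\|Y_o\|_6\le2$. Proposition \ref{green}(a) gives $\wh B(o)\le Y_o(1+\bar uY_{o'})$, and the first bound follows by independence. From (\ref{moment}) with $s=6$, we also get
\begin{description}
\item[1)] \qquad $\displaystyle\Big\|\max_{|z|=n}G(o,z)^2\Big\|_6\le2\big(\bar uf'(\bar x)^{1/6}\big)^n$.
\end{description}

For the second bound we may take $t<\infty$, by monotone convergence. We drop the index $t$ from $h$. Since $\nu$ has all moments and $m>1$, the size of generation $n$ has $L^4$ norm at most $Cm^n$. Together with (\ref{speed}), this shows that $\|h_o\|_4<\infty$.

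We expand $h_o^2$ as a sum over pairs of vertices, and group the pairs by their last common ancestor $z$. By (\ref{last}),
\[
h_o^2\le\sum_zG(o,z)^2Q_z,\qquad
Q_z=(1+k_z)^2+2(1+k_z)\lm\sum_ch_c+\lm^2\sum_{c\ne c'}h_ch_{c'},
\]
where $c,c'$ run over the children of $z$. Given $k_z$, the $h_c$ are independent copies of $h_o$, and none of them is squared in $Q_z$. Minkowski's inequality, conditionally on $k_o$, thus gives $\|Q_o\|_3\le C\|h_o\|_3^2$. Applying it again, conditionally on the first $n$ generations, we obtain
\begin{description}
\item[2)] \qquad $\displaystyle\Big\|\sum_{|z|=n}Q_z\Big\|_3\le Cm^n\|h_o\|_3^2$.
\end{description}
By 1), 2), H\"older's inequality and (\ref{M}),
\[
\|h_o\|_4^2=\|h_o^2\|_2\le C\sum_{n\ge0}\big(\bar u\,m f'(\bar x)^{1/6}\big)^n\|h_o\|_3^2\le C\|h_o\|_3^2 .
\]
On the other hand, $\|h_o\|_3\le\|h_o\|_1^{1/9}\|h_o\|_4^{8/9}$. Since $\|h_o\|_4$ is finite, we conclude that $\|h_o\|_4\le CX^t$.

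Finally, (\ref{last}) applied in $\wh T$ gives
\[
\wh h^t(o)\le\wh B(o)^{1/2}\Big(\deg o+\lm\sum_{c\sim o}h_c\Big).
\]
The first factor is bounded in $L^{12}$, and the second has $L^4$ norm at most $CX^t$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmMF}}

With Lemma \ref{RH}, the inequalities of Aizenman and Newman \cite{AN} can be averaged over the tree.

\begin{lemma}\label{ineq}
\ \begin{description}
\item[a)] For $0\le\lm<\lm'\le\bar\lm$, one has $1/X(\lm)-1/X(\lm')\le C(\lm'-\lm)$, where $1/\infty=0$.
\item[b)] If $\lm\le\bar\lm$ and $X(\lm)<\infty$, then
\[
\chi(\lm)\le X(\lm)\le C\chi(\lm),\qquad E_\lm W^2+E_\lm|R|^2\le CX(\lm)^3 .
\]
\end{description}
\end{lemma}

\begin{proof}
a) We obtain the rate $\lm'$ by adding new arrows at rate $\delta=\lm'-\lm$. Decomposing a path at its first new arrow, we get
\[
G^t_{\lm'}(o,y)\le G^t_\lm(o,y)+\delta\sum_z\sum_{z'\sim z}G^t_\lm(o,z)\,G^t_{\lm'}(z',y),
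\]
where the subscripts now indicate the rate. Let $\phi(z)$ be the average of $\wh h^t_{\lm'}$ over the neighbors of $z$ in $\wh T$. Jensen's inequality and (\ref{mtp}) give $\|\phi(o)\|_2\le\|\wh h^t_{\lm'}(o)\|_2$. For $t<\infty$, it follows from (\ref{mtp2}) and Lemma \ref{RH} that
\[
X^t(\lm')-X^t(\lm)\le\delta\,E\big[\phi(o)\,\wh h^t_\lm(o)\big]\le C\delta\,X^t(\lm)X^t(\lm').
\]
We divide by $X^t(\lm)X^t(\lm')$ and let $t\to\infty$.

b) The first infection of a vertex has mean duration $1$, so $\chi\le X$. For the converse, we apply Proposition \ref{green}(b) to each $L_v$ and sum over $v$. By (\ref{mtp2}) and Lemma \ref{RH},
\[
E\sum_vL_v^2\le E\wh B(o)+2E\big[\wh B(o)\,\wh h^\infty(o)\big]\le CX .
\]
Since $k_v$ is independent of $\{v\in R\}$, the Schwarz inequality gives
\[
X^2\le E\sum_{v\in R}(1+k_v)^2\cdot E\sum_vL_v^2\le C\chi X .
\]
Hence $X\le C\chi$. Next, Proposition \ref{green}(b) with $w_y=1+k_y$ gives, in the same way,
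\[
EW^2\le E\big[\wh h^\infty(o)^2\big]+2E\big[\wh h^\infty(o)^3\big]\le CX^3 .
\]
Finally, $|R|$ is at most the total number of recoveries. This number differs from its compensator $\sum_vL_v\le W$ by a variable with second moment $E\sum_vL_v$. So $E|R|^2\le2EW^2+2X\le CX^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMF}(a)]
Let $\lm_0=\sup\{\lm:X(\lm)<\infty\}$. Since $W=\infty$ on survival, $\lm_0\le\lm_1<\bar\lm$. Since $X(0)=1+m$, Lemma \ref{ineq}(a) shows that $\lm_0>0$. Let $\lm<\lm_0$. We let $\lm'\downarrow\lm_0$ in Lemma \ref{ineq}(a), and then use Lemma \ref{ineq}(b) and Proposition \ref{sharp}:
\[
\frac{c_2}{\lm_0-\lm}\le X(\lm)\le C\chi(\lm)\le\frac C{\lm_1-\lm}.
\]
Letting $\lm\uparrow\lm_0$ shows that $\lm_0=\lm_1$. Therefore
\begin{equation}\label{gamma}
X(\lm)\asymp\chi(\lm)\asymp(\lm_1-\lm)^{-1},\qquad\lm<\lm_1.
\end{equation}
\end{proof}

\begin{proof}[Proof of the upper bounds in (b) and (c)]
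We use the relative entropy method of Dewan and Muirhead \cite{DM}, in the manner of Hutchcroft \cite{Hut}. Let $0<\lm<\lm_1\le\lm'$. Observe the tree, the recoveries, and the arrows leaving infected vertices. Stop when the infection dies out or when the accumulated part of $W$ reaches $k$. The event $\{W\ge k\}$ is determined by this observation.

The laws of the observation under $P_\lm$ and $P_{\lm'}$ differ only in the rate of the arrows. The total time during which directed edges are observed is at most $W$. So the relative entropy of the first law with respect to the second is at most
\[
\Big(\lm'-\lm-\lm\ln\frac{\lm'}\lm\Big)E_\lm W\le\frac{(\lm'-\lm)^2}{2\lm}X(\lm).
\]
Relative entropy dominates $\int(\sqrt{dP_\lm}-\sqrt{dP_{\lm'}})^2$, and hence $(\sqrt{P_\lm(A)}-\sqrt{P_{\lm'}(A)})^2$ for each observed event $A$. With Markov's inequality, this gives
\[
P_{\lm'}(W\ge k)\le\Big(\frac2k+\frac{(\lm'-\lm)^2}{\lm}\Big)X(\lm).
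\]
Take $\lm=\lm_1-\e$ and $\lm'=\lm_1+\e$, and let $k\to\infty$. By (\ref{gamma}), $\theta(\lm_1+\e)\le C\e$ for small $\e$.

Next take $\lm=\lm_1-k^{-1/2}$ and $\lm'=\lm_1$, with $k$ large. We get $P_{\lm_1}(W\ge k)\le Ck^{-1/2}$. The number of observed recoveries is dominated by a Poisson variable of mean $k$, so $P_{\lm_1}(|R|\ge2k,\,W<k)\le1/k$. The upper bound in (c) follows.
\end{proof}

\begin{proof}[Proof of the lower bounds in (b) and (c)]
We apply Lemma \ref{sprinkle} with $\lm=\lm_1-\e/K$ and $\lm+\delta=\lm_1+\e$. By (\ref{gamma}), we can fix $K\ge1$ so that $EN\ge2$ for all small $\e$. By Lemma \ref{ineq}(b), $E[N(N-1)]\le C/\e$. The survival probability $q>0$ of the embedded process satisfies
\[
1-q=E(1-q)^N\le1-qEN+\tfrac12q^2E[N(N-1)].
\]
Hence $\theta(\lm_1+\e)\ge q\ge2/E[N(N-1)]\ge\e/C$.

For (c), it suffices to consider large $k$. Let $\lm=\lm_1-c_3k^{-1/2}$. By the upper bound already proved,
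\[
E_\lm\big[|R|\,{\bf1}\{|R|<k\}\big]\le E_{\lm_1}\min(|R|,k)\le C\sqrt k .
\]
By (\ref{gamma}), this is at most $\chi(\lm)/2$ if $c_3$ is small. The Schwarz inequality and Lemma \ref{ineq}(b) then give
\[
P_{\lm_1}(|R|\ge k)\ge P_\lm(|R|\ge k)\ge\frac{\chi(\lm)^2}{4E_\lm|R|^2}\ge\frac{1}{C\sqrt k}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmB}(a)}

Condition (\ref{B}) implies $\lm_1>0$. We work at $\lm=\lm_1$. Fix $\ell>\eta$ so large that $\beta=1-e^{-\lm\ell}$ satisfies $m(1-\eta)\beta>1$. We call a vertex $c\ne o$ a \emph{bottleneck} if $c\in R$ and $L^c\le\ell$. The \emph{rank} of $v\in R$ is the number of bottlenecks on the geodesic from $o$ to $v$, including $v$. Let $a_j$ be the expected number of bottlenecks of rank $j$.

Whether $v$ lies in $R$, whether it is a bottleneck, and its rank are all determined without looking at $T_v$ or its marks. Theorem \ref{thmB}(a) follows from the next two lemmas.

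\begin{lemma}\label{bott1}
$\chi(\lm_1)\le C\sum_{j\ge1}a_j$.
\end{lemma}

\begin{lemma}\label{bott2}
Under (\ref{B}), there is $\alpha<1$ such that $a_j\le\beta^{(1-\alpha)j}$ for all $j\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bott1}]
Fix $j\ge0$. Let $x_n$ be the expected number of vertices of $R$ of rank $j$ in generation $n$. Let $y_n$ be the expected number of bottlenecks of rank $j+1$ in generation $n$. The vertices counted by $x_n$ have on average $mx_n$ children $c$, which we split into three classes.
\begin{itemize}
\item Those with $L^c\le\eta$ number on average at most $\eta mx_n$, by (\ref{short}).
\item Those with $L^c>\ell$ are infected with conditional probability at least $\beta$, by (\ref{enter}). They then have rank $j$.
\item Those with $\eta<L^c\le\ell$ are infected with conditional probability at least $1-e^{-\lm\eta}$. They are then bottlenecks of rank $j+1$.
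\end{itemize}
Consequently, $m(1-\eta)x_n\le\beta^{-1}x_{n+1}+Cy_{n+1}$. By (\ref{b1}), $x_n\le1$. So we may multiply by $z^n$, with $z<1$, and sum:
\[
\Big(m(1-\eta)-\frac1{\beta z}\Big)\sum_nx_nz^n\le Ca_{j+1}.
\]
We let $z\uparrow1$ and sum over $j$.
\end{proof}

We now turn to Lemma \ref{bott2}. In any fixed tree, a given vertex is unlikely to be reached through many bottlenecks. Hence $t$ independent trials in the same tree multiply this probability by about $t$. A large star placed in front supplies these trials, and (\ref{B}) says that such a star is present with probability much larger than $1/t$. If $a_j$ were too large, this would contradict (\ref{b1}).

\begin{proof}[Proof of Lemma \ref{bott2}]
Put $\lm_*=\min(\lm_1,1/2)$. By (\ref{B}), there is $\alpha\in(0,1)$ such that
\begin{equation}\label{tail}
\nu([k,\infty))\ge\exp(-\alpha c_0\lm_*^2k)\quad\text{for all large }k.
\end{equation}
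Fix $j,n\ge1$. For a descendant $w$ of $v$, consider the process on $T_v$ started from $v$. Let $\varphi(v,w)$ be the probability, given $T$, that in this process $w$ is a bottleneck of rank $j$ and is first infected by time $n$. We set $\varphi(v,w)=0$ if $|w|-|v|>n$. Then
\[
a_{j,n}:=E\sum_w\varphi(o,w)\uparrow a_j\quad\text{as }n\to\infty .
\]
For $r\ge1$, define
\[
q_r(v)=\sum\varphi(o,v_1)\varphi(v_1,v_2)\cdots\varphi(v_{r-1},v),
\]
where the sum is over successive vertices $v_1,\ldots,v_{r-1}$ on the geodesic from $o$ to $v$. We claim the following.
\begin{description}
\item[1)] \quad $q_r(v)\le P^T(v\text{ is reached by time }rn)$.
\item[2)] \quad $q_r(v)\le\beta^{jr}$.
\item[3)] \quad $E\sum_{|v|=N}q_r(v)\ge a_{j,n}^r/(rn)$ for some $N\le rn$.
\end{description}

For 1), note that a geodesic contains at most one bottleneck of rank $j$. We restart the process there, and repeat. Each term of $q_r(v)$ is the probability that the successive restarts occur at $v_1,\ldots,v_{r-1},v$, each within time $n$ and distance $n$ of the previous one. These events are disjoint.

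For 2), we reveal the marks along a geodesic, using the increasing $\sigma$-fields $\mathcal F_c$. By (\ref{enter}), each vertex $c$ with $0<L^c\le\ell$ is infected with conditional probability at most $\beta$. If it is not infected, then neither is any later vertex. So the geodesic contains $j$ bottlenecks with probability at most $\beta^j$. That is, the sum of $\varphi(v,w)$ over the vertices $w$ of any descending path from $v$ is at most $\beta^j$. Iterating gives 2).

For 3), recall that $\varphi(o,w)$ does not depend on $T_w$. Hence $E\sum_vq_r(v)=a_{j,n}^r$, and only the generations $1,\ldots,rn$ contribute.

Now let $r$ be large, and put
\[
t=\lfloor\beta^{-jr}\rfloor,\qquad k=\Big\lceil\frac{\ln(tr^2)}{c_0\lm_*^2}\Big\rceil .
\]
Suppose that the root has at least $k+1$ children. Let $c$ be the first of them, and consider the process on the star formed by $o$ and $k$ other children. By (\ref{star}) and monotonicity in $\lm$, it is alive at time $tr^2$ with probability at least $1/4$.

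The interval $[0,tr^2]$ contains $M=\lfloor tr^2/(rn+1)\rfloor$ windows of unit length, separated by gaps of length $rn$. Call a window successful if, during it, an arrow goes from $o$ to $c$ while $o$ is infected in the process on the star. If that process is alive at the start of a window, success has conditional probability at least some $p>0$ which depends only on $\lm$. Thus the probability that it is alive at time $tr^2$ with fewer than $t$ successes is at most $P(\mathrm{Bin}(M,p)<t)$. This tends to $0$ as $r\to\infty$, because $M/t\to\infty$.

Hence, with probability at least $1/5$, the vertex $c$ is infected at $t$ times which are at least $rn$ apart and are independent of the marks of $T_c$. From each of these times we follow the paths in $T_c$ for a duration $rn$. Given the tree and these times, the $t$ trials are independent. By 1) and 2), with $q_r$ computed in $T_c$, a vertex $v\in T_c$ is therefore reached with probability at least
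\[
\tfrac15\big(1-(1-q_r(v))^t\big)\ge\tfrac1{10}\,t\,q_r(v).
\]
Since $T_c$ is a copy of $T$, we get from (\ref{b1}) and 3) that
\[
1\ge b_{N+1}\ge\nu([k+1,\infty))\;\frac{t\,a_{j,n}^r}{10\,rn}.
\]
We take $r$-th roots and let $r\to\infty$. By (\ref{tail}), this gives $1\ge\beta^{\alpha j}\beta^{-j}a_{j,n}$. It remains to let $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}(b) and Proposition \ref{weak}}

\begin{proof}[Proof of Theorem \ref{thmB}(b)]
Define $\lm$ by $a=c_0\lm^2/2$, with $a$ so small that $\lm\le1/3$. Since $\nu([k,\infty))\ge\e e^{-ak}$, it is enough to show that $\theta(\lm)=0$, for then $\lm_1\ge\lm$. Put
\[
u=6\lm^2<1,\qquad s=c_0/72,\qquad x=1+3su=1+a/2 .
\]
Let $f_0$ and $f_1$ be the generating functions of $\nu_0$ and of the geometric law in (\ref{pert}). Since $x<e^a$, both $f_1(x)$ and $f_1'(x)$ are finite. As $s$ is an absolute constant, for all small $a$ we have
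\[
f_0(1+2u)\le2,\qquad u^sf_0'(x)\le1/2 .
\]
We then take $\e$ so small that $m>1$, $\delta:=2\e f_1(x)\le su$ and $\e f_1'(x)<1/2$.

We build the tree by declaring each vertex special with probability $\e$, and ordinary otherwise. Special vertices use the geometric law, and ordinary ones use $\nu_0$. Cut the tree at some generation, and set $Y'_v=1$ there. At earlier generations, let $Y'_v=0$ for special $v$ and $Y'_v=\prod_c(1+uY'_c)$ for ordinary $v$. Put $Y''=Y-Y'\ge0$. We show by induction, starting from the cut, that
\begin{description}
\item[1)] \qquad $EY'_v\le2$ \ and \ $E(Y''_v)^s\le\delta$.
\end{description}
Suppose that 1) holds for the children $c$ of $v$. Then
\begin{equation}\label{xs}
E(1+uY_c)^s\le1+suEY'_c+E(Y''_c)^s\le x .
\end{equation}
Clearly $EY'_v\le f_0(1+2u)\le2$. If $v$ is special, then $Y''_v=Y_v$. If $v$ is ordinary, then
\[
Y''_v\le\sum_cuY''_c\prod_{c'\ne c}(1+uY_{c'}).
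\]
Therefore $E(Y''_v)^s\le\e f_1(x)+u^sf_0'(x)\delta\le\delta$, which proves 1).

Removing the cut in (\ref{xs}) gives $E(1+uY_o)^s\le x$. Since $2s\le1$, we have
\[
P^T(v\in R)\le\min(1,G(o,v))\le G(o,v)^{2s}.
\]
By (\ref{moment}), $b_n(\lm)\le f(x)(u^sf'(x))^n$. This tends to $0$, because $u^sf'(x)\le\frac12+\e f_1'(x)<1$. Hence $\theta(\lm)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
By induction on the generation at which the tree is cut, $EY_o\le y$. So $G(o,o)<\infty$ a.s., by Proposition \ref{green}(a). Since $G(o,o)$ is the expected number of recoveries of the root given $T$, we get $\lm\le\lm_2$. For the Poisson law, take $y=e$ and $6\lm^2=1/(ed)$. Finally, $(6ed)^{-1/2}>1/(d-1)\ge\lm_1$ when $d\ge19$.
\end{proof}

\section{Appendix}

By monotone convergence, it suffices to prove Proposition \ref{green} for finite trees.

\subsection{Proof of Proposition \ref{green}(a)}

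We define, starting from the leaves, numbers $S_v,B_v$ and a function $H_v$ on $T_v$. A child $c$ of $v$ is called \emph{heavy} if $\lm^2B_c>1/4$, and \emph{light} otherwise. We set
\[
(s_c,\kappa_c)=\begin{cases}\big(1+\lm S_c,\ (1+\lm S_c)^{-1}\big)&\text{if $c$ is heavy,}\\[2pt]
\big(\exp(\lm^2B_c),\ 1\big)&\text{if $c$ is light,}\end{cases}
\]
and
\[
H_v(v)=S_v=\prod_cs_c,\qquad H_v(y)=\lm S_v\kappa_cH_c(y)\quad(y\in T_c),\qquad B_v=\sum_{y\in T_v}H_v(y)^2 .
\]

\begin{lemma}\label{hold}
$G_v(v,y)\le H_v(y)$ for all $v$ and all $y\in T_v$.
\end{lemma}

Let us first derive Proposition \ref{green}(a) from the lemma. We have
\[
B_v=S_v^2\Big(1+\sum_c\kappa_c^2\lm^2B_c\Big)\le\prod_cs_c^2\,(1+\kappa_c^2\lm^2B_c).
\]
Write $w=\lm^2B_c$. For a light child, the factor is $e^{2w}(1+w)$, which is at most $1+6w$ on $[0,1/4]$ by convexity. For a heavy child, we use $S_c^2\le B_c$ and $\sqrt w\le2w$ to bound the factor by $(1+\sqrt w)^2+w\le1+6w$. By induction, $B_v\le Y_v$. This gives the first inequality.

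The same bounds show that $s_c^2\le1+uY_c$. Also $(s_c\kappa_c)^2\le e^{1/2}<6$. Hence, for $y\in T_c$,
\[
H_v(y)^2\le u\,H_c(y)^2\prod_{c'\ne c}(1+uY_{c'}).
\]
Iterating along the geodesic, and using $H_y(y)^2\le B_y\le Y_y$, we get the second inequality.

\begin{proof}[Proof of Lemma \ref{hold}]
We argue by induction on the height of $T_v$. Let $K$ consist of $v$ and of the descendants which are reached from $v$ by steps to heavy children. Then $T_v\setminus K$ is a union of subtrees $T_c$, where $c$ is a light child of some $x\in K$.

\smallskip\emph{Step 1: independent copies in the light subtrees.}
We modify the process as follows. Each arrow from an infected $x\in K$ to a light child $c$ launches a new contact process on $T_c$, started from $c$, with its own independent marks. While $c$ is infected in this copy, the copy sends return arrows to $x$ at rate $\lm$, and these infect $x$.

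The modified process dominates the original one on $K$. To couple them, let each vertex of $T_c$ which is infected in the original process follow the recovery marks and outgoing arrows of the oldest copy in which it is infected.

A copy evolves on its own once launched. The time from its launch to its last return arrow, taken to be $0$ if there is none, is at most the sum of the times of all its return arrows. With $p_t$ computed in $T_c$, its mean is thus at most
\[
\lm\int_0^\infty t\,p_t(c,c)\,dt=\lm\int_0^\infty\!\!\int_0^\infty p_{s+t}(c,c)\,ds\,dt\le\lm\sum_yG_c(c,y)^2\le\lm B_c ,
\]
where we used the induction hypothesis. We add a constant to this time so that its mean is exactly $\lm B_c$. The copy is called \emph{pending} for the resulting duration after its launch.

\smallskip\emph{Step 2: held vertices.}
Using the same marks, we define a set of \emph{held} vertices of $K$. Initially only $v$ is held. An arrow from a held vertex to a heavy child makes that child held. An arrow from a held vertex to a light child launches a copy. A held vertex $x$ is released at its first recovery mark at which no child of $x$ is held and no copy launched from $x$ is pending.

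Every vertex of $K$ which is infected in the modified process is held. Indeed, a vertex is released only at a recovery mark. If $x$ is infected by its parent, then the parent is held and the same arrow makes $x$ held. If $x$ is infected by a heavy child or by a return arrow, then that child is held or that copy is pending, so $x$ has not been released.

\smallskip\emph{Step 3: mean holding times.}
We claim that a holding period of $x\in K$ has mean $S_x$, and that during it each $y\in K\cap T_x$ is held for a mean time $H_x(y)$. Assume this for the heavy children of $x$, and imagine that $x$ is held forever. Its children then evolve independently.

A heavy child $c$ alternates between free periods, which are exponential with mean $1/\lm$, and holding periods of mean $S_c$. The probability that it is free tends to $(1+\lm S_c)^{-1}=1/s_c$. The pending copies at a light child $c$ form an $M/G/\infty$ queue with arrival rate $\lm$ and mean service time $\lm B_c$. The probability that this queue is empty tends to $\exp(-\lm^2B_c)=1/s_c$.

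Therefore the recovery marks of $x$ which find all heavy children free and all queues empty occur at asymptotic rate $\prod_c1/s_c=1/S_x$. They cut the time axis into i.i.d.\ cycles, each distributed as a holding period of $x$. By the renewal theorem, a cycle has mean $S_x$.

For a heavy child $c$ and $y\in K\cap T_c$, the long-run fraction of time during which $y$ is held is $H_c(y)/(\lm^{-1}+S_c)=\lm\kappa_cH_c(y)$. By the renewal-reward theorem, $y$ is held for a mean time $S_x\lm\kappa_cH_c(y)=H_x(y)$ per cycle. This proves the claim.

\smallskip\emph{Step 4: conclusion.}
The vertex $v$ has a single holding period, after which no vertex is held. Steps 1--3 thus prove the lemma for $y\in K$. If $y\in T_c$, where $c$ is a light child of $x\in K$, then (\ref{last}) and the induction hypothesis give
\[
G_v(v,y)\le\lm H_v(x)H_c(y)=H_v(y).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{green}(b)}

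Let $\xi_t$ be the infected set at time $t$, and let $V=\sum_yw_yL_y$. Let $\Gamma(A)$ be the mean of $V$ for the process started from the set $A$. Then
\[
\Gamma(\xi_t)+\int_0^t\sum_{y\in\xi_s}w_y\,ds
\]
is a square integrable martingale of finite variation, which starts from $g(o)$ and converges to $V$. By additivity, $0\le\Gamma(A\cup\{z\})-\Gamma(A)\le g(z)$. So the martingale jumps by at most $g(z)$ when $z$ changes state. The expected number of recoveries of $z$ is $G(o,z)$, and each infection of $z$ is followed by a recovery. The variance of $V$, which is the expected sum of the squared jumps, is therefore at most $2\sum_zG(o,z)g(z)^2$. \qed

\end{document}
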